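\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\ddb{i\partial\bar\partial}
\def\db{\bar\partial}
\def\e{\epsilon}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\B{{\bf B}}
\begin{document}

\begin{center}
{\Large\bf THE $C^1$ CONVERGENCE OF BERGMAN GEODESICS\\[4pt]
IN THE SPACE OF K\"AHLER POTENTIALS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $L$ be a positive line bundle over a compact complex manifold $X$ of dimension $n$. Phong and Sturm \cite{PS} showed that the geodesic joining two positively curved metrics on $L$ can be recovered from geodesics of Bergman metrics. In this article we ask whether the derivatives converge as well. We prove that the convergence always holds in $C^1$ when $n\le2$, and that it can fail in $C^1$ on every $(X,L)$ with $n\ge4$. The time derivatives converge uniformly in all dimensions, at a rate which is optimal for $n\ge2$.

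\medskip
The question goes back to \cite[\S5]{PS}, where bounds on the derivatives of Bergman geodesics are proposed as an approach to the regularity of geodesics. The first bound asked for there is one on the initial acceleration. B\l ocki and Darvas \cite{BD} recently raised the problem of $C^{1,\alpha}$ convergence again.

\medskip
We first fix the notation. Let $h_0$ and $h_1=h_0e^{-\phi_1}$ be smooth metrics on $L$ with positive curvature forms $\omega$ and $\omega_{\phi_1}$, where $\omega_\phi=\omega+\ddb\phi$. Let $\phi_t$, $0\le t\le1$, be the geodesic from $\phi_0=0$ to $\phi_1$. It belongs to $C^{1,1}(X\times[0,1])$, by Chen \cite{Ch} and Chu-Tosatti-Weinkove \cite{CTW}. For $s\in H^0(L^k)$ write $|s|=|s|_{h_0^k}$ and
$$\|s\|_i^2=\int_X|s|^2e^{-k\phi_i}\,\omega_{\phi_i}^n,\qquad i=0,1.$$
Choose a basis $s_j$ which is orthonormal for $\|\cdot\|_0$ and such that the $e^{\lambda_j}s_j$ are orthonormal for $\|\cdot\|_1$, with $\lambda_j\in\R$. The Bergman geodesic is
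\begin{equation}
\phi(t;k)=\frac1k\log(k^{-n}B_t),\qquad B_t=\sum_je^{2\lambda_jt}|s_j|^2 .
\end{equation}
The theorem of \cite{PS} says that $[\sup_{k\ge l}\phi(t;k)]^*\to\phi_t$ uniformly. Berndtsson \cite{B1,B2} strengthened it to
\begin{equation}\label{bern}
|\phi(t;k)-\phi_t|\le C\,\frac{\log k}{k}.
\end{equation}
More is known in the presence of symmetry: Song and Zelditch \cite{SZ} proved $C^2$ convergence for toric metrics, and Feng \cite{Fe} proved $C^\infty$ convergence for torus-invariant metrics on abelian varieties. For general endpoints, Finski \cite{Fi} showed that the operator with eigenvalues $2\lambda_j/k$ is asymptotically Toeplitz with symbol $\dot\phi_0$. The Laplacian estimates of \cite{BD} concern the Bergman kernel of a single potential and assume a positive lower bound for its curvature. Such a bound is not available along geodesics (see \cite{GS,XY}).

\begin{theorem}
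Let $h_0,h_1$ be as above. There is a constant $C$ such that the following hold on $X\times[0,1]$ for all large $k$.

{\rm(a)} In every dimension,
$$|\dot\phi(t;k)-\dot\phi_t|\le C\sqrt{\frac{\log k}{k}},\qquad
0\le\ddot\phi(t;k)\le C\log k,\qquad \ddot\phi(0;k)+\ddot\phi(1;k)\le C.$$

{\rm(b)} If $n=1$, then $\|\phi(t;k)-\phi_t\|_{C^{1,\alpha}}=O(k^{-\gamma})$ for all $0<\alpha<1$ and $\gamma<\frac{1-\alpha}2$.

{\rm(c)} If $n=2$, then $\|\phi(t;k)-\phi_t\|_{C^1}\le C(\log k)^{-1/80}$.
\end{theorem}

\begin{theorem}
Let $(X,L)$ be any polarized manifold of dimension $n$.

{\rm(a)} If $n\ge2$, there exist $h_0,h_1$ and $c>0$ such that, for all large $k$,
$$\sup|\phi(t;k)-\phi_t|\ge c\,\frac{\log k}k,\quad
\sup|\dot\phi(t;k)-\dot\phi_t|\ge c\sqrt{\frac{\log k}k},\quad
\sup\ddot\phi(t;k)\ge c\log k,$$
the suprema being taken over $X\times[0,1]$.

{\rm(b)} If $n\ge4$, there exist $h_0,h_1$, a point $p\in X$ and $c>0$ such that, for all large $k$,
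$$\sup_X|\nabla\phi(\tfrac12;k)-\nabla\phi_{1/2}|\ge c,\qquad
{\rm tr}_\omega\,\omega_{\phi(1/2;k)}(p)\ge ck .$$
In particular, no subsequence of the Bergman geodesics converges in $C^1$.
\end{theorem}

{\it Remark 1.} Thus (\ref{bern}) and Theorem 1(a) are optimal on every polarized manifold of dimension at least two. The bound on $\ddot\phi$ sought in \cite{PS} holds at the endpoints and can fail in between. In Theorem 1(b) one cannot take $\alpha=1$, since geodesics need not be $C^2$ \cite{LV,DL}.

\medskip
{\it Remark 2.} We do not decide whether $C^1$ convergence always holds when $n=3$.

\medskip
To prove Theorem 1, we write $B_t$ as a superposition of the Bergman kernels of the norms $\|s\|_0^2+e^a\|s\|_1^2$. These norms are integrals over $X$, although their weights are not plurisubharmonic. To bound their Bergman metrics, one has to convert a section with a large derivative at a point into a section with a large value there. For surfaces the Ohsawa-Takegoshi theorem misses the required bound by a factor $\log k$. We recover this factor by showing that extremal sections cannot concentrate.

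For Theorem 2, we choose the endpoints so that a given singular curve is a leaf of the Monge-Amp\`ere equation. A node suffices for part (a). For part (b) we use a cone on which the potential is the real part of a function $T$ that is holomorphic on each branch, but is not the restriction of a holomorphic function. This forces the values of all sections at the vertex to be smaller than usual by a factor $1/k$. The function $T$ is chosen so that one first derivative escapes this constraint.

\section{The variance estimate}

Throughout, $k$ is large and $dV=\omega^n$. The letters $c,C$ denote positive constants which do not depend on $k$, on $t$, on the parameter $a$ below, or on points of $X$.

\bigskip
$\bullet$ We begin with the standard tools. Embed $X$ in projective space by a fixed power $L^{m_0}$, and let $d\le1$ be the chordal distance. Given $x\in X$ and a tangent direction at $x$, there are unitary homogeneous coordinates $Z_i$ such that $z_i=Z_i/Z_0$, $1\le i\le n$, are coordinates centered at $x$ on a polydisc $U_x$ of fixed size, with $\partial/\partial z_1$ in the given direction.

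\medskip
(TYZ) For $i=0,1$, the functions $\log(k^{-n}B_ie^{-k\phi_i})$ are bounded in every $C^r$ norm \cite{Z}.

\medskip
(H) Consider a line bundle with a possibly singular metric on $X$, or on the product of $X$ with an annulus. Suppose that its curvature plus the Ricci form dominates a continuous positive form $\Theta$. Then for every $\db$-closed $(0,1)$-form $\alpha$ with $\int|\alpha|^2_\Theta<\infty$, the equation $\db u=\alpha$ is solvable, and the solution orthogonal to the $L^2$ holomorphic sections satisfies $\int|u|^2\le\int|\alpha|_\Theta^2$ \cite{D82}.

\medskip
(OT) If $\varphi$ is plurisubharmonic on $U_x$, every holomorphic function $f$ on $\{z_n=0\}$ has a holomorphic extension $F$ with $\int_{U_x}|F|^2|z_n|^{-1}e^{-\varphi}\le C\int_{z_n=0}|f|^2e^{-\varphi}$ \cite{OT,D00}.

\medskip
(L) There is an $m_1$ with the following property. If $\Psi$ is quasi-plurisubharmonic with $k\omega+\ddb\Psi\ge m_1\omega$, then for each holomorphic section $f$ of $L^k$ on $U_x$ there is $F\in H^0(L^k)$ with $F(x)=f(x)$ and $\int_X|F|^2e^{-\Psi}dV\le C\int_{U_x}|f|^2e^{-\Psi}dV$. Indeed, one cuts $f$ off and applies (H) with an additional pole $n\log|z|^2$.

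\medskip
Finally, suppose that the real Hessian of a function $\varphi$ is bounded above by $C$. Then $\varphi$ lies below a paraboloid touching it at any given point $y$, and the mean value inequality gives
\begin{equation}\label{mean}
|s(y)|^2e^{-k\varphi(y)}\le Ck^n\int_{d(\cdot,y)\le k^{-1/2}}|s|^2e^{-k\varphi}dV .
\end{equation}

\bigskip
$\bullet$ For $s=\sum c_js_j$ put $\|s\|_t^2=\sum|c_j|^2e^{-2\lambda_jt}$, so that $B_t=\sup_s|s|^2/\|s\|_t^2$. For $a\in\R$ define
$$K_a=\sup_s\frac{|s|^2}{\|s\|_0^2+e^a\|s\|_1^2}=\sum_j\frac{|s_j|^2}{1+e^{a-2\lambda_j}},$$
$$g_a=\min\Big(0,\phi_1-\frac ak\Big),\qquad \psi_a=\inf_{0\le t\le1}\Big(\phi_t-\frac{ta}k\Big).$$
Then $\psi_a\le g_a$, and $\|s\|_0^2+e^a\|s\|_1^2$ is comparable to $\int|s|^2e^{-kg_a}dV$. The function $\psi_a$ is the Legendre transform studied in \cite{RWN,DR}. It is $\omega$-plurisubharmonic by Kiselman's minimum principle \cite{Ki}. Being infima, $g_a$ and $\psi_a$ are uniformly Lipschitz, with Hessians uniformly bounded above. Since $\Delta\psi_a\ge-C$, the Hessian of $\psi_a$ is bounded below as well.

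Termwise comparison and termwise integration give
\begin{equation}\label{mix}
e^{at}K_a\le B_t,\qquad B_t=\frac{\sin\pi t}{\pi}\int_{\R}e^{at}K_a\,da\quad(0<t<1).
\end{equation}
For fixed $x\in X$ and $0<t<1$, we write $\langle\cdot\rangle$ for the average in $a$ with respect to the probability density $\pi^{-1}\sin(\pi t)\,e^{at}K_a(x)/B_t(x)$.

\begin{lemma}\label{basic}
{\rm(a)} $c\le K_ae^{-k\psi_a}\le Ck^n$ and $c\le B_te^{-k\phi_t}\le Ck^n$.

{\rm(b)} $\langle|\nabla\psi_a-\nabla\phi_t|^2(x)\rangle\le Ck^{-1}\log k$.
\end{lemma}

Part (a) is a form of Berndtsson's estimate (\ref{bern}); for the bound on $K_a$, compare Berman \cite{Be}.

\medskip
{\it Proof.} The path $\phi(t;k)$ is a subsolution of the geodesic equation \cite[Lemma 1]{PS}. So (TYZ) and the comparison principle give the upper bound for $B_t$, and (\ref{mix}) then gives the one for $K_a$. The lower bound for $K_a$ follows from (OT), applied $n$ times, and (L), with the weight $\Psi=(k-m_1)\psi_a+m_1\sup\psi_a=k\psi_a+O(1)$. The lower bound for $B_t$ follows from (\ref{mix}), because $\phi_t=\sup_a(\psi_a+ta/k)$ by convexity in $t$.

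For (b), let $D_a=\phi_t-ta/k-\psi_a$. It is nonnegative with bounded Hessian, so $|\nabla D_a|^2\le CD_a$. From $\psi_a\le g_a$ we get $kD_a\ge t(-a-Ck)$ and $kD_a\ge(1-t)(a-Ck)$. By (a),
$$\langle e^{kD_a/2}\rangle\le Ck^n\sin(\pi t)\int_{\R}e^{-kD_a/2}da\le Ck^{n+1}.$$
Jensen's inequality gives $\langle D_a\rangle\le Ck^{-1}\log k$. Q.E.D.

\bigskip
$\bullet$ Fix $x$. As in \cite[\S5]{PS}, let $Z$ be the random variable which takes the value $2\lambda_j$ with probability $e^{2\lambda_jt}|s_j(x)|^2/B_t(x)$. We denote probability and expectation by $P_t$ and $E_t$. The mean of $Z$ is $k\dot\phi(t;k)$ and its variance is $k\ddot\phi(t;k)$. For $t$ away from the endpoints, Lemma \ref{basic} controls both tails of $Z$. At $t=0$ the lower tail needs a separate argument.

\begin{lemma}\label{tail}
$P_0(Z\le k\dot\phi_0(x)-R)\le Ce^{-cR/\sqrt k}$ for all $R\ge0$.
\end{lemma}

{\it Proof.} Since $|\lambda_j|\le Ck$, we may assume $\sqrt k\le R\le Ck$. Let $\sigma$ be a section with $\|\sigma\|_0=1$ which maximizes $|\sigma(x)|$. The probability in question is $\|\Pi\sigma\|_0^2$, where $\Pi$ is the projection on the span of the $s_j$ with $2\lambda_j\le k\dot\phi_0(x)-R$. The off-diagonal estimate for the Bergman kernel of $h_0^k$ \cite{MM} says that $|\sigma(y)|^2\le Ck^ne^{-c\sqrt k\,d(x,y)}$.

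Put $a=k\dot\phi_0(x)-R/2$. As $\dot\phi_0$ is Lipschitz, we have $\dot\phi_0\ge a/k$, and hence $\psi_a=0$, on a ball of radius $r=cR/k$ about $x$. Let $\chi$ be a cutoff supported in the ball of radius $r/2$, equal to $1$ on the ball of radius $r/4$, with $|\nabla\chi|\le C/r$. The metric $h_0^ke^{-(k-m_1)\psi_a}$ has curvature $k\omega$ near the support of $\chi$. So (H) gives a holomorphic section $s=\chi\sigma-u$ with
$$\int|u|^2e^{-k\psi_a}dV\le\frac C{kr^2}\int_{d(x,\cdot)\ge r/4}|\sigma|^2dV\le Ce^{-cR/\sqrt k}.$$
Since $\psi_a\le g_a$, it follows that $\|s-\sigma\|_0^2\le Ce^{-cR/\sqrt k}$ and $e^a\|s\|_1^2\le C$. Finally $\|\Pi s\|_0^2\le e^{a-R/2}\|s\|_1^2\le Ce^{-R/2}$. Q.E.D.

\begin{theorem}\label{var}
$E_t(Z-k\dot\phi_t(x))^2\le Ck\log k$ for $0\le t\le1$. For $t=0,1$, the bound is $Ck$.
\end{theorem}

{\it Proof.} By symmetry we may take $t\le\frac12$. Let $W=Z-k\dot\phi_t(x)$. If $t+\eta\in[0,1]$, Lemma \ref{basic} gives
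\begin{equation}\label{mgf}
E_te^{\eta W}=e^{-\eta k\dot\phi_t}B_{t+\eta}/B_t\le Ck^ne^{Ck\eta^2}.
\end{equation}
When $t=0$, the factor $k^n$ can be omitted by (TYZ). Taking $\eta=k^{-1/2}$ and using Lemma \ref{tail}, we obtain $E_0W^2\le Ck$.

In general let $\eta=\sqrt{\log k/k}$. Then (\ref{mgf}) gives $P_t(W\ge R)\le k^Ce^{-\eta R}$. If $t\ge\eta$, the same bound holds for $P_t(W\le-R)$. If $t<\eta$, we use that $P_t(Z\le b)$ decreases in $t$ for each $b$. This gives
$$P_t(W\le-R)\le P_0(Z\le k\dot\phi_0(x)+Ck\eta-R),$$
to which Lemma \ref{tail} applies. Integrating these tails proves the theorem. Q.E.D.

\section{The Bergman metric in dimensions one and two}

In this section we write $\ell=\log k$.

\begin{theorem}\label{metric}
We have $\ddb\log K_a\le Ck\ell\,\omega$ if $n=1$, and $\ddb\log K_a\le Ck^2\ell^{-1/40}\omega$ if $n=2$.
\end{theorem}

{\it Proof.} Let $\psi$ and $g$ be obtained from $\psi_a$ and $g_a$ by subtracting $\sup\psi_a$, so that $-C\le\psi\le0$. Fix $x$, a direction $\partial_1=\partial/\partial z_1$, and a section $s$ with
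$$s(x)=0,\qquad\int|s|^2e^{-kg}dV=1 .$$
By the extremal formula for the Bergman metric (see \cite[\S2]{BD}), it suffices to find a section $F$ with $F(x)=\partial_1s(x)$ for which $\int|F|^2e^{-kg}dV$ is at most $Ck\ell$, respectively $Ck^2\ell^{-1/40}$. We may assume $\partial_1s(x)\ne0$. Set
$$v=k^{-n}|s|^2e^{-k\psi},\qquad v_0=k^{-n}|s|^2e^{-kg}\le v .$$
Lemma \ref{basic} and the Schwarz lemma on a ball of radius $k^{-1/2}$ give
\begin{equation}\label{schwarz}
v\le C\min(1,k\,d(\cdot,x)^2).
\end{equation}
If $n=1$, then $\int_{U_x}|s/z_1|^2e^{-k\psi}dV\le Ck\ell$, and (L) completes the proof. From now on $n=2$ and $\e=1/40$. There are four steps.

\medskip
Step 1. We construct a weight which is low where $s$ concentrates. The kernel $N(z,y)=\log\frac12(d(z,y)^2+\frac1k)$ satisfies
\begin{equation}\label{kernel}
-C\ell\le N\le0,\qquad \ddb_zN\ge\big(ck\,{\bf 1}_{\{d(z,y)\le k^{-1/2}\}}-C\big)\omega .
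\end{equation}
Let $\rho=|Z_2|/|Z|$, which is comparable to $|z_2|$ on $U_x$, and put
$$q(z)=\int_XN(z,y)\,\rho(y)^{1/2}\,(|s|^2e^{-kg})(y)\,dV(y).$$
Then $q\le0$ and $\ddb q\ge-C\omega$. If $\rho(z)=0$, then $\rho(y)\le d(z,y)$, so $q(z)\ge-C$. Where $\rho\ge Ck^{-1/2}$, (\ref{mean}) gives $q\le-c\,\ell\,v_0\rho^{1/2}$. Hence $(v_0\rho^{1/2})^{1-\e}e^q\le C\ell^{\e-1}$ there, and this inequality is trivial where $\rho\le Ck^{-1/2}$. For a large fixed $m$, define
$$\Psi_0=(\e k-m)\psi+(1-\e)\log(k^{-2}|s|^2)+q,\qquad\Psi=\Psi_0+\log\rho .$$
Then
\begin{equation}\label{curv}
k\omega+\ddb\Psi\ge(\e k-m)\omega_\psi+(m-C)\omega ,
\end{equation}
with $C$ independent of $m$, and the same holds for $\Psi_0$. Moreover $e^{\Psi_0}$ is comparable to $e^{k\psi}v^{1-\e}e^q$. Since $\psi\le g$, we obtain
\begin{equation}\label{gain}
e^{\Psi}\le Ce^{k\psi},\qquad
e^{\Psi-kg}\le Cv_0^{1-\e}\rho\,e^q\le C\min\big(v_0^{1-\e},\ \rho^{1/2}\ell^{\e-1}\big).
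\end{equation}

\medskip
Step 2. On the disc $\{z_2=0\}\subset U_x$, (\ref{schwarz}) gives
$$\int|s/z_1|^2e^{-\Psi_0}\le Ck^2\int v^\e|z_1|^{-2}\le Ck^2\ell .$$
By (OT) and (L), there is a global section with value $\partial_1s(x)$ at $x$ whose squared norm in $L^2(e^{-\Psi}dV)$ is at most $Ck^2\ell$. Take the section of least norm with this value, and let $F$ be its multiple with $\int|F|^2e^{-\Psi}dV=1$. It remains to prove that
\begin{equation}\label{goal}
\int|F|^2e^{-kg}dV\le C\ell^{-1-\e}.
\end{equation}

\medskip
Step 3. Let $w=k^{-2}|F|^2e^{-k\psi}$. By (\ref{gain}) the measure $\mu=k^2w\,dV$ has bounded mass, and by (\ref{mean}) we have $w\le C$. We claim that
\begin{equation}\label{nonconc}
\int_{\{w\ge\ell^{-4}\}}\rho^2|F|^2e^{-\Psi}dV\le C\ell^{-1/5}.
\end{equation}
We use the method of Berndtsson and Charpentier \cite{BC}, with a weight built from $F$ itself. Put
$$G=\log\Big(w+\frac1k\Big)+\frac1\ell\int N(\cdot,y)\,d\mu(y)-A,\qquad b=-\frac14\log(-G),$$
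where the constant $A$ is so large that $-G\ge1/\e$. These functions are $C^{1,1}$, and $G=\log(w+\frac1k)+O(1)\ge-C\ell$. The function $\log(|F|^2+ke^{k\psi})$ is $k\omega$-plurisubharmonic. Together with (\ref{kernel}) and (\ref{mean}), this gives for large $k$
$$\ddb G\ge-k\omega_\psi-\omega+c\,k\ell^{-1}w\,\omega .$$
Now $\ddb b=4\,i\partial b\wedge\db b+\ddb G/(-4G)$. So by (\ref{curv}), if $m$ is large, (H) applies to $L^{k-m_0}$ with the weight $\Psi+b$ and
$$\Theta=4\,i\partial b\wedge\db b+(1+c\,k\ell^{-2}w)\,\omega .$$

Using $h_0^{m_0}$, regard $u=\bar Z_2F$ as a smooth section of $L^{k-m_0}$. Then $|u|$ is comparable to $\rho|F|$, and $|\db u|\le C|F|$. By minimality, $F$ is orthogonal in $L^2(e^{-\Psi})$ to the holomorphic sections vanishing at $x$. As $Z_2(x)=0$, it follows that $e^bu$ is orthogonal in $L^2(e^{-\Psi-b})$ to all holomorphic sections. Since $|\db b|^2_\Theta\le\frac14$, (H) yields
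$$\int|u|^2e^{b-\Psi}\le\int|\db u+u\,\db b|_\Theta^2\,e^{b-\Psi}
\le C\int\frac{e^b\,|F|^2e^{-\Psi}}{1+c\,k\ell^{-2}w}+\frac12\int|u|^2e^{b-\Psi}.$$
Where $w\le k^{-1/2}$ we have $e^b\le C\ell^{-1/4}$, and elsewhere the denominator exceeds $c\sqrt k\,\ell^{-2}$. Therefore $\int|u|^2e^{b-\Psi}\le C\ell^{-1/4}$. On $\{w\ge\ell^{-4}\}$ we have $e^b\ge c(\log\ell)^{-1/4}$, and (\ref{nonconc}) follows.

\medskip
Step 4. We cover $X$ by three sets and estimate their contributions to (\ref{goal}). By (\ref{gain}), the set $\{v_0<\ell^{-2}\}$ contributes at most $C\ell^{-2+2\e}$. On $\{v_0\ge\ell^{-2},\,w<\ell^{-4}\}$ we have $|F|^2e^{-kg}\le k^2w\le\ell^{-2}|s|^2e^{-kg}$, so this set contributes at most $\ell^{-2}$. Finally, by (\ref{gain}), H\"older's inequality and (\ref{nonconc}), the set $\{w\ge\ell^{-4}\}$ contributes at most
$$C\ell^{\e-1}\int_{\{w\ge\ell^{-4}\}}\rho^{1/2}|F|^2e^{-\Psi}dV\le C\ell^{\e-1-1/20}=C\ell^{-1-\e}.$$
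This proves (\ref{goal}). Q.E.D.

\section{Proof of Theorem 1}

Part (a) is immediate from Theorem \ref{var}.

\medskip
For (b) and (c), let $f=\log K_a-k\psi_a$, so that $|f|\le C\log k$ by Lemma \ref{basic}. We claim that
\begin{equation}\label{grad}
|\nabla f|\le Ck\,\e_k,
\end{equation}
where $\e_k=k^{-1/2}\log k$ if $n=1$, and $\e_k=(\log k)^{-1/80}$ if $n=2$.

If $n=1$, then $|\Delta f|\le Ck\log k$ by Theorem \ref{metric}, and (\ref{grad}) is the interior gradient estimate on a disc of radius $k^{-1/2}$.

If $n=2$, restrict $f$ to a coordinate disc $\{|z|\le R\}$, $R=k^{-1/2}$, with arbitrary center and direction. The function $f+Ck|z|^2$ is subharmonic and is $O(\log k)$. Let $\mu$ be its Riesz measure and $\mu(r)$ the mass of $\{|z|\le r\}$. Jensen's formula gives $\mu(r)\log(R/r)\le C\log k$. Thus $\mu(R/2)\le C\log k$ and $\mu(k^{-3/4})\le C$. Also $\mu(r)\le C(k\e_kr)^2$ by Theorem \ref{metric}. Differentiating the Poisson-Jensen formula, and splitting the integral at $|z|=(k\e_k)^{-1}$ and $|z|=k^{-3/4}$, we get
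$$|\nabla f(0)|\le\frac{C\log k}R+C\int_{|z|\le R/2}\frac{d\mu}{|z|}\le Ck\e_k+Ck^{3/4}\log k .$$
This proves (\ref{grad}).

\medskip
Combining (\ref{grad}) with Lemma \ref{basic}(b) gives
$$\big\langle|k^{-1}\nabla\log K_a-\nabla\phi_t|^2\big\rangle\le C\e_k^2 .$$
On the other hand, differentiating (\ref{mix}) gives
$$\nabla\log B_t=\langle\nabla\log K_a\rangle,\qquad
\Delta\log B_t=\langle\Delta\log K_a\rangle+\big\langle|\nabla\log K_a-\nabla\log B_t|^2\big\rangle .$$
Let $E=\phi(t;k)-\phi_t$. The first identity, part (a) and (\ref{bern}) show that $\|E\|_{C^1}\le C\e_k$. This proves (c).

If $n=1$, the second identity and part (a) show that $|(\partial_t^2+\Delta)E|\le C(\log k)^2$. The boundary values of $E$ are bounded in $C^2$ by (TYZ). The $W^{2,p}$ estimate on $X\times[0,1]$ then gives $\|E\|_{C^{1,\beta}}\le C_\beta(\log k)^2$ for all $\beta<1$. Interpolation with the $C^1$ bound proves (b). Q.E.D.

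\section{Geodesics with a singular leaf}

\subsection{Construction of the endpoints}

Fix a positively curved metric on $L$. We can choose coordinates $(\zeta,x_1,\dots,x_{n-1})$ near a closed ball $\bar\B_3$ of radius $3$, and a frame of $L$, in which its weight $\varphi$ is negative on $\bar\B_1$ and positive on $\bar\B_3\setminus\B_2$. From now on sections, $B_t$ and potentials are expressed in this frame, and $|s|$ is the ordinary absolute value. This adds the same smooth function on $\B_3$ to $\phi(t;k)$ and to $\phi_t$.

Let $r=1/20$ and $x_0=\zeta-re^{1/2}$, and let $p$ be the point where all the $x_i$ vanish. We consider two models. In each, $y$ denotes the coordinates $x_i$ not included in $x$.

\medskip
{\it Model A} ($n\ge2$). Here $x=(x_0,x_1)$, $f=x_1^2-x_0^2$ and $T=0$.

\medskip
{\it Model B} ($n\ge4$). Here $x=(x_0,\dots,x_3)$, $f=(f_1,f_2,f_3)$ with $f_i=x_i^8-x_0^8$, and
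\begin{equation}\label{Q}
T=\chi\,\frac{Q}{x_0},\qquad Q=\e\,(x_1x_2x_3)^7\Big(1+\frac{x_1^2}{x_2^2}-\frac{x_2^2}{2x_1^2}\Big).
\end{equation}
The constant $\e>0$ is small. The function $\chi$ is smooth on ${\bf P}^3$, equal to $1$ for $|x_0|\ge|x|/4$ and to $0$ for $|x_0|\le|x|/8$. Thus $Q$ is a polynomial of degree $21$, and $T$ is homogeneous of degree $20$ and of class $C^{19}$. The set $\{f=0\}$ is a union of lines on which $|x_0|=|x|/2$. Hence
\begin{equation}\label{cone}
|x|^8\le C|f|\quad\hbox{on }\{|x_0|\le|x|/4\},
\end{equation}
and outside this cone $T=Q/x_0$ is holomorphic.

\medskip
In both models let $\Gamma=\{f=0,\ y=0\}$, let $A=\{w\in\C:\frac12<|w|<3\}$, and set
$$u=2\,{\rm Re}\,T+|f|^2(1+|x|^2)+|y|^2,\qquad V(w,\cdot)=|\zeta/w|^2+u .$$
Since $\log|f|^2$ is plurisubharmonic, the Levi form of the middle term of $u$ is at least $c|f|^2\ddb|x|^2$ on $\bar\B_3$. In Model B, the Levi form of ${\rm Re}\,T$ is $O(\e|x|^{18})$ and is supported in the cone (\ref{cone}). So for $\e$ small,
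$$\ddb u\ge c|f|^2\ddb|x|^2+\ddb|y|^2 .$$
Near each point of $\Gamma\setminus\{p\}$, the functions $(\zeta,f,y)$ are local coordinates. It follows that $V$ is plurisubharmonic on $A\times\B_3$, and that $V(w,\cdot)$ is strictly plurisubharmonic where $x\ne0$.

Let $\vartheta(x)\ge0$ be a cutoff with small support, equal to $1$ near $x=0$. For $i=0,1$, add a small multiple of $\vartheta(x)(1+|x|^2)$ to $V(e^i,\cdot)$. Then replace $T$ by $(1-\vartheta(Rx))T$ with $R$ large, which is a $C^2$-small change. The result $V_i$ is smooth and strictly plurisubharmonic on $\bar\B_3$. It satisfies $V_i\ge V(e^i,\cdot)$, with equality near the circles $\Gamma\cap\{|\zeta|=re^i\}$. (Here and below, $e^i$ stands for $1$ or $e$.)

In Model A we make one more change. We add to $V_i$ the term
$$\beta\,\vartheta_i\,(e^{-i}|\zeta|-r)^2,$$
where the cutoff $\vartheta_i\ge0$ equals $1$ near the circle lying in the line $x_1=x_0$, and $0$ near the circle lying in $x_1=-x_0$. We fix $0<\beta\le1$ so small that $V_i$ stays strictly plurisubharmonic.

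Now fix $\delta>0$ so small that $\delta V$ and $\delta V_i$ are greater than $\varphi+c$ on $\B_1$ and less than $\varphi-c$ on $\B_3\setminus\B_2$. We define $h_i$ to be the metric whose weight is a regularized maximum of $\delta V_i$ and $\varphi$ on $\B_3$, and which is the fixed metric elsewhere. It is smooth and positively curved. Its weight equals $\delta V_i$ on $\B_1$ and is at least $\max(\delta V_i,\varphi)$ on $\B_3$. We write $\kappa=k\delta$.

\subsection{Upper and lower bounds for sections}

Given $s=\sum c_js_j$ with $\|s\|_t=1$, put $s^\tau=\sum c_je^{\lambda_j(\tau-t)}s_j$ for $0\le{\rm Re}\,\tau\le1$. This family is holomorphic and bounded in $\tau$, with $s^t=s$ and $\|s^\tau\|_{{\rm Re}\,\tau}=1$. By (TYZ),
\begin{equation}\label{flat}
|s^\tau|^2\le Ck^ne^{\kappa V_i}\quad\hbox{on }\B_1,\hbox{ when }{\rm Re}\,\tau=i\in\{0,1\}.
\end{equation}
This will give the upper bounds. For the lower bounds, we use the Gaussians
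$$G_\gamma=\exp\big(\kappa(\gamma\zeta/w-\gamma^2/2)\big),\qquad
|G_\gamma|^2=\exp\big(\kappa(|\zeta/w|^2-|\zeta/w-\gamma|^2)\big),$$
where $\gamma$ is real and close to $r$.

\begin{lemma}\label{glue}
Let $g=g_k\in C^2(\B_3)$ satisfy $|g|^2\le Ce^{\kappa u}$ and $|\db g|^2\le Ck^{-3n-4}|x|^{2n+4}e^{\kappa u}$. Then there is a holomorphic map $S:A\to H^0(L^k)$ such that $S-gG_\gamma$ vanishes with its first derivatives at $(e^{1/2},p)$, and such that for $0\le t\le1$,
$$|S-gG_\gamma|^2\le Ck^{-n-2}e^{\kappa V}\quad\hbox{on }\{e^t\}\times\B_1,$$
$$\|S(e^t)\|_t^2\le Ck^{-n-2}+C\max_{i=0,1}\ \max_{|w|=e^i}\int_{\B_3}|gG_\gamma|^2e^{-\kappa V_i}.$$
\end{lemma}

{\it Proof.} The weight $U=\max(\delta V,\varphi)$ extends, by the fixed metric, to a Lipschitz semipositive metric on $L$ over $A\times X$. Let $\theta\in C_0^\infty(\B_3)$ equal $1$ on $\B_2$. The term $gG_\gamma\db\theta$ is exponentially small relative to $e^{kU/2}$. We solve $\db v=\db(\theta gG_\gamma)$ by (H). As weight we take $(k-m)U+m(\varphi+|w|^2)$, with $m$ large and fixed, plus a quasi-plurisubharmonic function with the pole $(n+2)\log{\rm dist}^2$ at $(e^{1/2},p)$.

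Then $\int|v|^2e^{-kU}\le Ck^{-3n-4}$, and the pole forces the $1$-jet of $v$ to vanish at $(e^{1/2},p)$. On balls of radius $1/k$, the weight $kU$ has bounded oscillation, and at the center $|v|^2\le Ck^{2n+2}\int|v|^2+Ck^{-2}\sup|\db v|^2$. Hence $|v|^2e^{-kU}\le Ck^{-n-2}$ for $1\le|w|\le e$. Put $S=\theta gG_\gamma-v$. The norm estimate holds on the circles $|w|=1$ and $|w|=e$. It extends to the annulus between them because, writing $S=\sum c_j(w)s_j$, the function $\|S(w)\|^2_{\log|w|}=\sum|c_j(w)|^2|w|^{-2\lambda_j}$ is subharmonic. Q.E.D.

\medskip
When $|w|=1$ or $e$, the map $(\zeta/w-\gamma,f,y)$ has finitely many zeros, and they are nondegenerate. Therefore
\begin{equation}\label{laplace}
\int_{\B_3}e^{-ck(|\zeta/w-\gamma|^2+|f|^2+|y|^2)}\le Ck^{-n}.
\end{equation}

\subsection{An almost holomorphic function}

The next lemma is the reason for the choice of $Q$ in (\ref{Q}).

\begin{lemma}\label{formal}
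In Model B there is a function $g$ satisfying the hypotheses of Lemma \ref{glue}, such that $g-x_0$ vanishes with its first derivatives at $p$, and
$$|g|^2e^{-\kappa u}\le Ce^{-\kappa(|f|^2/2+|y|^2)} .$$
\end{lemma}

{\it Proof.} Let $\mathcal R=\C[x][x_0^{-1}]$ and $I=(f_1,f_2,f_3)\subset\mathcal R$. We first construct homogeneous polynomials $P_l\in\C[x]$ of degree $20l+1$, with $P_0=x_0$, such that
\begin{equation}\label{induct}
\sum_{j=0}^l\frac{(-Q/x_0)^j}{j!}\,P_{l-j}\in I^{2l}.
\end{equation}
For $l=1$ take $P_1=Q$. For $l=2$ we need $P_2\equiv Q^2/2x_0$ modulo $I^4$. With $\xi=x_1^2/x_2^2$, the constant term cancels in the square:
$$Q^2=\e^2(x_1x_2x_3)^{14}\big(\xi^2+2\xi-\xi^{-1}+\tfrac14\xi^{-2}\big).$$
The four monomials have exponents $(18,10,14)$, $(16,12,14)$, $(12,16,14)$ and $(10,18,14)$. Each is divisible by a product of four factors $x_i^8=f_i+x_0^8$. Hence $Q^2\in I^4+x_0\C[x]$, and $P_2$ exists.

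For $l\ge3$, it suffices to show that every element of $\mathcal R$ of degree $20l+1$ is congruent modulo $I^{2l}$ to a polynomial. Such an element is a linear combination of terms $x_0^\nu x_1^{b_1}x_2^{b_2}x_3^{b_3}f^\alpha$ with $0\le b_i\le7$. If $|\alpha|\le2l-1$, then
$$\nu\ge20l+1-21-8(2l-1)=4l-12\ge0 .$$
This proves (\ref{induct}).

Now put $\sigma_l=\sum_{j\le l}(-T)^jP_{l-j}/j!$, which is homogeneous of degree $20l+1$. We have $|\sigma_l|\le C|f|^{2l}|x|^{4l+1}$, by (\ref{induct}) where $|x_0|\ge|x|/4$ and by (\ref{cone}) elsewhere. For a fixed large $M$, let
$$g=e^{\kappa T}\sum_{l=0}^M\kappa^l\sigma_l .$$
Then $g$ has the required $1$-jet, and $|g|\le C|e^{\kappa T}|(1+\kappa|f|^2)^M$ gives the required bound. Since $\db\sigma_l=-\sigma_{l-1}\db T$, the sum for $\db g$ telescopes to
$$\db g=\kappa^{M+1}e^{\kappa T}\sigma_M\,\db T .$$
This form is supported in the cone (\ref{cone}). Thus
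$$|\db g|^2e^{-\kappa u}\le Ck^{2M+2}|x|^{40M+40}e^{-ck|x|^{16}}\le Ck^{\,n-M/2}|x|^{2n+4},$$
and it suffices to take $M=8n+8$. Q.E.D.

\section{Proof of Theorem 2}

{\it Part} (a). We use Model A. Let $p_k$ be the point $x_0=x_1=k^{-1/8}$, $y=0$. Define $\eta=\eta(t)$ by $\zeta(p_k)=(r+\eta)e^t$, and consider the interval of $t$ on which $\kappa\beta\eta^2\le\frac12\log k$. On it $t=\frac12+o(1)$. We claim that on this interval
\begin{equation}\label{kink}
c\le\frac{B_t(p_k)}{k^ne^{\kappa(r+\eta)^2}\big(1+k^{-1/4}e^{\kappa\beta\eta^2}\big)}\le C .
\end{equation}

For the upper bound, let $\|s\|_t=1$, and let $F_\pm(\tau)$ be the value of $s^\tau$ at the point $\zeta=(r+\eta)e^\tau$, $x_1=\pm x_0$, $y=0$ of $\B_1$. By (\ref{flat}) and the maximum principle on the strip,
$$|F_-|^2\le Ck^ne^{\kappa(r+\eta)^2},\qquad|F_+|^2\le Ck^ne^{\kappa(r+\eta)^2+\kappa\beta\eta^2}.$$
The two functions agree at the real point $\tau_1$ where $x_0=0$, and $|t-\tau_1|\le Ck^{-1/8}$. By Cauchy's estimate, $|s(p_k)|=|F_+(t)|\le\sup|F_-|+Ck^{-1/8}\sup|F_+|$, as required.

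For the lower bound we apply Lemma \ref{glue} twice. With $g=1$ and $\gamma=r+\eta$, (\ref{laplace}) gives $B_t(p_k)\ge ck^ne^{\kappa(r+\eta)^2}$. Next take $g=x_0+x_1$ and $\gamma=r+(1+\beta)\eta$. The integral in Lemma \ref{glue} concentrates at one point on each line. Near the point on $x_1=-x_0$ we have $|g|\le C|f|$, so the contribution is $O(k^{-n-1})$. Near the point on $x_1=x_0$, the exponent contains the extra term $\beta(|\zeta/w|-r)^2$. Since
$$\min_\varrho\big[(\varrho-\gamma)^2+\beta(\varrho-r)^2\big]=\beta(1+\beta)\eta^2,$$
integration in polar coordinates bounds this contribution by $Ck^{-n}e^{-\kappa\beta(1+\beta)\eta^2}$. On our interval this bound also dominates $k^{-n-1}$. Hence
$$\|S(e^t)\|_t^2\le Ck^{-n}e^{-\kappa\beta(1+\beta)\eta^2},\qquad
|S(e^t)(p_k)|^2\ge ck^{-1/4}e^{\kappa(r+\eta)^2-\kappa\beta^2\eta^2},$$
and (\ref{kink}) follows.

\medskip
Define $\eta_*>0$ by $\kappa\beta\eta_*^2=\frac14\log k$, and let $t_*$ be the corresponding time. At $p_k$, (\ref{kink}) reads
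$$\phi(t;k)=\delta(r+\eta)^2+\delta\beta\max(0,\eta^2-\eta_*^2)+O(1/k).$$
The first term is convex in $t$, and $d\eta/dt$ is close to $-r$. So for $0<\varsigma\le\eta_*$,
\begin{equation}\label{second}
\phi(t_*+\varsigma;k)+\phi(t_*-\varsigma;k)-2\phi(t_*;k)\ge c\,\eta_*\varsigma-C/k .
\end{equation}
The same second difference of $\phi_t$ is at most $C\varsigma^2$. Taking for $\varsigma$ a small fixed multiple of $\eta_*$, we find $\sup|\phi(t;k)-\phi_t|\ge c\eta_*^2$.

Now take for $\varsigma$ a large fixed multiple of $1/(k\eta_*)$. Then (\ref{second}) shows that $\dot\phi(t;k)$ increases by at least $c\eta_*$ on $[t_*-\varsigma,t_*+\varsigma]$, while $\dot\phi_t$ varies by $O(\varsigma)=o(\eta_*)$. Thus $\sup|\dot\phi(t;k)-\dot\phi_t|\ge c\eta_*$ and $\sup\ddot\phi(t;k)\ge ck\eta_*^2$. Since $\eta_*^2$ is a constant multiple of $k^{-1}\log k$, part (a) is proved.

\bigskip
{\it Part} (b). We use Model B. We show first that
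\begin{equation}\label{small}
B_{1/2}(p)\le Ck^{n-2}e^{\kappa r^2}.
\end{equation}
Let $\|s\|_{1/2}=1$. For each triple $\xi=(\xi_1,\xi_2,\xi_3)$ of eighth roots of unity, let $F_\xi(\tau)$ be the value of $s^\tau e^{-\kappa T}$ at the point $\zeta=re^\tau$, $x=x_0(1,\xi)$, $y=0$ of $\Gamma\cap\B_1$. It is holomorphic and bounded on the strip. By (\ref{flat}), $|F_\xi|^2\le Ck^ne^{\kappa r^2}$.

Near $\tau=\frac12$ we may regard $\tau=\log(\zeta/r)$ as a function of $x_0$. Then $H(x)=s^{\tau(x_0)}(x,0)$ is a holomorphic germ at $0\in\C^4$, with $H(0)=s(p)$. Let $H_{20}$ be its homogeneous part of degree $20$. By Cauchy's estimate, the coefficient of $x_0^{20}$ in $F_\xi$ satisfies
$$H_{20}(1,\xi)-\kappa\,Q(\xi)\,s(p)=O(k^{n/2}e^{\kappa r^2/2}).$$
Multiply by $\xi_1\xi_2\xi_3$ and average over $\xi$. A monomial $\xi^b$ survives only if every $b_i\equiv7$ modulo $8$, which requires degree at least $21$. So the first term disappears, while the average of $\xi_1\xi_2\xi_3Q(\xi)$ is $\e$. This proves (\ref{small}).

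\medskip
Next apply Lemma \ref{glue} to the function $g$ of Lemma \ref{formal}, with $\gamma=r$. By (\ref{laplace}), the section $s=S(e^{1/2})$ satisfies
$$\|s\|^2_{1/2}\le Ck^{-n},\qquad s(p)=0,\qquad|\partial_\zeta s(p)|^2=e^{\kappa r^2}.$$
The extremal formula for the Bergman metric and (\ref{small}) now give
\begin{equation}\label{big}
\partial_\zeta\partial_{\bar\zeta}\log B_{1/2}(p)\ge\frac{|\partial_\zeta s(p)|^2}{\|s\|^2_{1/2}\,B_{1/2}(p)}\ge ck^2 .
\end{equation}
This is the second assertion of (b).

For the first, suppose that $|\nabla\phi(\frac12;k)-\nabla\phi_{1/2}|\le\eta$ on $X$, for some $\eta>0$ and infinitely many $k$. Choose a complex affine function $\Lambda$ such that $2\,{\rm Re}\,\Lambda$ is the $1$-jet of $\phi_{1/2}$ at $p$. Consider the holomorphic vector-valued function $F=(e^{\lambda_j/2-k\Lambda}s_j)_j$. On the ball of radius $1/(\eta k)$ about $p$, the function $\log|F|^2$ oscillates by at most $C+C/(\eta^2k)$. For $k\ge\eta^{-2}$, Cauchy's estimate gives
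$$\partial_\zeta\partial_{\bar\zeta}\log B_{1/2}(p)\le\frac{|\partial_\zeta F(p)|^2}{|F(p)|^2}\le C\eta^2k^2 .$$
For small $\eta$ this contradicts (\ref{big}). Q.E.D.

\section{Remarks}

$\bullet$ On $X={\bf P}^n$, Theorem 2(b) describes the worst possible behavior. A holomorphic vector field lifts to a first order operator $D$ on $H^0(L^k)$. Cauchy's estimate on balls of radius $1/k$ gives $\|Ds\|_i\le Ck\|s\|_i$ for $i=0,1$, and the three lines theorem gives the same bound for $\|\cdot\|_t$. Hence $|Ds|^2\le Ck^2B_t\|s\|_t^2$. Since the vector fields span the tangent bundle,
$$|\nabla\phi(t;k)|\le C,\qquad\omega_{\phi(t;k)}\le Ck\,\omega .$$
So on ${\bf P}^n$ with $n\ge4$, Bergman geodesics are always uniformly Lipschitz and converge in $C^\alpha$ for every $\alpha<1$, but they need not converge in $C^1$.

\bigskip
$\bullet$ Besides $C^1$ convergence for threefolds, two questions remain open here. One is whether $C^{1,\alpha}$ convergence holds for surfaces; by Theorem 2(a), it cannot come from a uniform $C^2$ bound on $X\times[0,1]$. The other is whether the uniform Lipschitz bound holds on every manifold of dimension $n\ge3$.

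\end{document}
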